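\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\E{\mathbb E}\def\PP{\mathbb P}\def\OO{\mathcal O}
\def\T{\mathcal T}\def\G{\mathcal G}\def\EE{\mathcal E}\def\W{\mathcal W}
\def\ee{\varepsilon}\def\one{\mathbf 1}\def\reg{\one_{\mathrm{reg}}}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fc{\mathfrak c}\def\fe{\mathfrak e}
\def\fg{\mathfrak g}\def\fh{\mathfrak h}\def\fp{\mathfrak p}\def\fP{\mathfrak P}
\def\fr{\mathfrak r}\def\fs{\mathfrak s}
\DeclareMathOperator{\Nm}{Nm}
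\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\vol}{Vol}

\title{On Products of Generalized Arithmetic Progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that generalized arithmetic progressions $P_1,\dots,P_k\subset\C$ of rank at most $r$ and of arbitrary sizes $N_1,\dots,N_k\ge2$ satisfy
\[|P_1\cdots P_k|\gg_{k,r}\big|[N_1]\cdots[N_k]\big|.\]
Thus, up to a constant factor, the multiplication table of any shape is the smallest product of progressions. We also prove that every finite set $A\subset\C$ with $|A+A|\ll|A|$ has at least
\[\frac{|A|^k}{(\log|A|)^{k\log k-k+1+o(1)}}\]
products of $k$ elements, as conjectured by Xu and Zhou for integers. The exponent is sharp, and we give the corresponding bound for $k$ sets of different sizes.
\end{abstract}
\maketitle

\section{Introduction}

The multiplication table problem of Erd\H{o}s \cite{Erd} concerns the quantity
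\[M(N_1,\dots,N_k):=\big|[N_1]\cdots[N_k]\big|,\]
where $[N]=\{1,\dots,N\}$ and $A_1\cdots A_k=\{a_1\cdots a_k:a_i\in A_i\}$. Put $Q(x)=x\log x-x+1$ and $2\theta=Q(1/\log2)=0.086\ldots$. By the work of Ford \cite{Ford},
\begin{equation}\label{eq:ford}
M(N_1,N_2)\asymp\frac{N_1N_2}{(\log N_1)^{2\theta}(\log\log N_1)^{3/2}}\qquad(3\le N_1\le N_2).
\end{equation}
Koukoulopoulos found the order of $M(N,\dots,N)$ for every $k$ \cite{K10}, and that of $M(N_1,\dots,N_k)$ for $k\le6$ and in a restricted range for larger $k$ \cite{K14}.

Elekes and Ruzsa \cite{ER} conjectured that no other arithmetic progression has substantially fewer products than $[N]$. Xu and Zhou \cite[Theorems 1.1 and 7.1]{XZ} confirmed this by showing that an $N$-term arithmetic progression $P\subset\Z$ satisfies
\[|P\cdot P|\ge N^2(\log N)^{-2\theta}(\log\log N)^{-7-o(1)}.\]
For two progressions of lengths $N_1\le N_2$ their lower bound is $N_1N_2(\log N_1)^{-\theta}(\log N_2)^{-\theta-o(1)}$. See \cite{BG} for results in function fields.

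In this paper we obtain the optimal order of magnitude for any number of factors, any sizes and any bounded rank. A \emph{progression of rank $r$} is a set
\[P=\{a+u_1b_1+\dots+u_rb_r:u_l\in\Z,\ 0\le u_l<L_l\}.\]
The positive integers $L_l$ are its \emph{sides}, and it is \emph{proper} if $|P|=L_1\cdots L_r$.

\begin{theorem}\label{thm:main}
Let $k\ge2$ and $r\ge1$. If $P_1,\dots,P_k\subset\C$ are progressions of rank at most $r$, each with at least two elements, then
\[|P_1\cdots P_k|\gg_{k,r}M(|P_1|,\dots,|P_k|).\]
\end{theorem}

Combining this with \eqref{eq:ford} and \cite[Corollary 1]{K10} gives explicit bounds. We write $A^k$ for the $k$-fold product set of $A$.

\begin{corollary}\label{cor:main}
Let $P,P'\subset\C$ be progressions of rank at most $r$ with $3\le N=|P|\le|P'|$. Then
\[|P\cdot P'|\gg_r\frac{|P||P'|}{(\log N)^{2\theta}(\log\log N)^{3/2}},\qquad
|P^k|\gg_{k,r}\frac{N^k}{(\log N)^{Q((k-1)/\log k)}(\log\log N)^{3/2}}.\]
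\end{corollary}

\begin{remark}
The case $r=1$, $P=P'\subset\Z$ of the first bound is \cite[Conjecture 7.2]{XZ}. The proof of Theorem~\ref{thm:main} is a direct comparison, so it also covers the shapes for which \cite{K14} does not determine the order of $M$. The dependence on $r$ cannot be removed (Section~\ref{sec:conclusion}).
\end{remark}

Progressions of bounded rank are the basic examples of sets with small sumset, and products of such sets form an extreme case of the sum-product problem. For real sets with $|A+A|\ll|A|$ one has $|A\cdot A|\gg|A|^2/\log|A|$ \cite{ER,Sol}, and Chang's divisor bound for progressions \cite{Chang} gives $|A^k|\ge|A|^{k-o(1)}$. For integer sets, Elekes and Ruzsa conjectured that the true power of the logarithm for $k=2$ is $Q(2)=2\log2-1$. Pomerance and S\'ark\"ozy \cite{PS} had obtained this exponent for dense subsets of $[N]$. Xu and Zhou obtained it for dense subsets of arithmetic progressions, and conjectured that the exponent for $k$ factors is $Q(k)$ \cite[Conjecture 7.3]{XZ}. Our method proves this in an asymmetric form. For $3\le N_1\le\dots\le N_k$, put $N_0=e$ and
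\[\Phi(N_1,\dots,N_k):=\prod_{i=1}^{k-1}\Big(\frac{\log N_i}{\log N_{i-1}}\Big)^{Q(k-i+1)}.\]

\begin{theorem}\label{thm:doubling}
Let $k\ge2$, and let $A_1,\dots,A_k\subset\C$ have sizes $3\le N_1\le\dots\le N_k$. If $|A_i+A_i|\le C|A_i|$ for all $i$, then
\[|A_1\cdots A_k|\ge\frac{N_1\cdots N_k}{\Phi(N_1,\dots,N_k)}\exp\Big(-O_{k,C}\big(\sqrt{\log\log N_{k-1}}\big)\Big).\]
In particular, $|A+A|\ll|A|$ implies $|A^k|\ge|A|^k(\log|A|)^{-Q(k)-o(1)}$.
\end{theorem}

This is sharp for all sizes, apart from the last factor (Section~\ref{sec:conclusion}).

\subsection{Proof ideas}
Following an idea of Chang \cite{Chang}, we move the progressions into a number field of bounded degree. We have no control over its discriminant or over the heights of the elements. As in \cite{Ford18,XZ}, we then look for a large part of $P_1\times\dots\times P_k$ with small multiplicative energy. We select it by a weight derived from the volume of a union of cubes, the quantity that governs $M$ in \cite{Ford,K14}. The weight decreases when a prime factor is added. This makes missing primes harmless, and it is the reason that we never have to evaluate $M$.

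There are two obstacles. First, primes that are large compared with a side are not equidistributed along that side. A branching argument shows that their contribution to each factor can be recovered from the product, up to boundedly many choices. Second, a field of large discriminant may have far more small primes than $\Q$. We therefore let the weight see only the primes of certain subfields, which change with the scale. The key step, Lemma~\ref{lem:key}, shows that coincidences of products that move any other primes are rare.

\subsection{Organization}
Section~\ref{sec:reduction} reduces both theorems to Theorem~\ref{thm:essential}. Section~\ref{sec:factor} sets up the factorization of the elements and a random model for it. We study the weight in this model in Section~\ref{sec:weight}, and pass from the model to the progressions in Section~\ref{sec:sieve}. Section~\ref{sec:energy} bounds the weighted energy and completes the proof. Section~\ref{sec:conclusion} discusses sharpness.

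\subsection{Notations}
The letters $p,q$ denote rational primes, and $\Z_{(p)}$ is the localization of $\Z$ at $p$. A number field $F$ has ring of integers $\OO_F$, and $\Delta_F$ is the absolute value of its discriminant. We write $\Nm$ for the absolute norm of an ideal, and $\Omega(\fa)$ for the number of prime ideal factors of $\fa$, with multiplicity. For a fractional ideal $\fa$ and a set $S$ of rational primes, $[\fa]_S$ is the part of $\fa$ supported above $S$. The notations $[\fa]_p$ and $[\fa]_{\le z}$ are analogous. By \emph{Harris's inequality} \cite{Harris} we mean that two decreasing functions of independent real random variables have nonnegative covariance.

\section{Reduction to the essential case}\label{sec:reduction}

Call a subset $P$ of a number field $K$ \emph{balanced} if $0\notin P$ and $|\sigma(x/x')|\le2$ for all $x,x'\in P$ and all embeddings $\sigma:K\to\C$. A single point counts as a progression of rank $0$.

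\begin{theorem}\label{thm:essential}
Given $k\ge2$, $r,D\ge1$ and $\eta\in(0,1)$, there is an integer $L^*$ with the following property. Let $K$ be a number field of degree at most $D$, and let $P_1,\dots,P_k\subset K$ be balanced proper progressions of rank at most $r$ with all sides at least $L^*$. Let $6\le N_1\le\dots\le N_k$ be integers with $|P_i|\le N_i$. Then, with constants depending only on $k,r,D,\eta$:
\begin{enumerate}
\item $|P_1\cdots P_k|\gg M(N_1,\dots,N_k)\prod_i(|P_i|/N_i)$;
\item on every subset of $P_1\times\dots\times P_k$ of density at least $\eta$, the number of values of $x_1\cdots x_k$ is at least
\[\Phi(N_1,\dots,N_k)^{-1}\exp\big(-O(\sqrt{\log\log N_{k-1}})\big)\prod_i|P_i|.\]
\end{enumerate}
\end{theorem}

The reduction rests on two lemmas.

\begin{lemma}\label{lem:specialize}
Let $P_1,\dots,P_k\subset\C$ be proper progressions of rank at most $r$. There are proper progressions $\tilde P_i$ with the same sides, in a number field of degree $O_{k,r}(1)$, and bijections $x\mapsto\tilde x$ from $P_i$ to $\tilde P_i$, such that $\prod x_i=\prod x_i'$ implies $\prod\tilde x_i=\prod\tilde x_i'$.
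\end{lemma}

\begin{proof}
Let $\mathbf c\in\C^s$, with $s\le k(r+1)$, list the initial terms and steps. Each relation $\prod x_i=\prod x_i'$ is a polynomial equation for $\mathbf c$ over $\Z$ of degree at most $k$. By B\'ezout's inequality, the degrees of the irreducible components of the variety defined by all these equations sum to at most $k^s$. A component $V$ containing $\mathbf c$ therefore has degree at most $k^s$, and is defined over a number field $E$ of degree at most $k^s$.

Properness fails on a finite union of hyperplanes, none of which contains $V$. Take a finite surjective linear projection $V\to\C^{\dim V}$ defined over $E$. The points of $V$ on these hyperplanes map into a proper subvariety, and we choose a rational point outside it. Its fibre has at most $k^s$ points and is stable under $\mathrm{Gal}(\overline\Q/E)$. Any point of the fibre gives suitable progressions in a field of degree at most $k^{2s}$.
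\end{proof}

\begin{lemma}\label{lem:balance}
Let $P$ be a proper progression of rank at most $r$ in a number field of degree at most $D$, and let $A\subseteq P\setminus\{0\}$ satisfy $|A|\ge\delta|P|$. For every positive integer $L^*$ there is a balanced proper progression $P'\subseteq P$ of rank at most $r$, with all sides at least $L^*$, such that
\[|A\cap P'|\ge\tfrac12\delta|P'|\qquad\text{and}\qquad|P|\ll_{r,D,\delta,L^*}|P'|\le|A|.\]
\end{lemma}

\begin{proof}
Let $H$ be a large integer depending on $r,D,\delta$. Fix the coordinates $u_l$ with $L_l<HL^*$ so that $A$ has density at least $\delta$ on the resulting slice. If the slice is a point, we are done. Otherwise cut each remaining side into $H$ nearly equal intervals. This cuts the slice into pieces of size at most $2|P|/H\le|A|$.

For an embedding $\sigma$, let $B$ be the maximum of $L_l|\sigma b_l|$ over the remaining sides. On each piece, $\sigma x$ varies by at most $2rB/H$. So if a piece contains $0$ or violates the condition at $\sigma$, then $|\sigma x|\le4rB/H$ throughout that piece. Varying the coordinate that attains $B$, we see that this inequality holds on a proportion $O(r/H)$ of the slice. Hence the unbalanced pieces cover a proportion at most $\delta/2$, and $A$ has density at least $\delta/2$ on some balanced piece.
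\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:doubling} assuming Theorem~\ref{thm:essential}]
For Theorem~\ref{thm:main}, order the factors by size and put $N_i=|P_i|$. Each $P_i$ contains a proper progression $A_i$ of rank at most $r$ and size $\gg_rN_i$ \cite[Section 3.6]{TV}. We may assume $|A_i|\ge2$, since any two points form a progression. For Theorem~\ref{thm:doubling}, Freiman's theorem \cite[Chapter 5]{TV} places $A_i$ in a proper progression of rank $O_C(1)$ and size $O_C(N_i)$.

In both cases each $A_i$ has density at least some $\delta\gg1$ in a proper progression of bounded rank. By Lemma~\ref{lem:specialize}, which does not increase $|A_1\cdots A_k|$, we may assume that these progressions lie in a field of bounded degree $D$. Take $\eta=(\delta/4)^k$ and the corresponding $L^*$. Lemma~\ref{lem:balance}, applied to $A_i\setminus\{0\}$, gives progressions $P_i'$ with $N_i\ll|P_i'|\le N_i$ on which $A_i$ has density at least $\delta/4$. Apply Theorem~\ref{thm:essential} to them, with $\max(N_i,6)$ in place of $N_i$. Part (1) gives Theorem~\ref{thm:main}. Part (2), for the set $\prod_i(A_i\cap P_i')$, gives Theorem~\ref{thm:doubling}.
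\end{proof}

\section{Prime factors of elements of progressions}\label{sec:factor}

Until the end of Section~\ref{sec:energy} we work under the hypotheses of Theorem~\ref{thm:essential}. Implied constants depend only on $k,r,D$, unless a subscript indicates otherwise. We take $\ee>0$ sufficiently small in terms of $k,r,D,\eta$, and $L^*=\lceil\ee^{-1/\ee}\rceil$.

\subsection{Levels}
List the sides of all the progressions as $L_1\le\dots\le L_m$. We may assume $m\ge1$. There is a partition $[m]=J_1\sqcup\dots\sqcup J_k$ such that $P_1\times\dots\times P_k$ is parametrized bijectively by
\[x_i(u)=a_i+\sum_{l\in J_i}u_lb_l,\qquad u\in U:=\prod_{l=1}^m\{0,\dots,L_l-1\}.\]
The symbols $\PP$ and $\E$ refer to a uniformly random $u\in U$. We write $u_{<j}$, $u_{\ge j}$ and so on for subvectors. The vector $u_{<j}$ takes $Z_j:=L_1\cdots L_{j-1}$ values.

Put $y_0=1$, $y_j=L_j^\ee\ge1/\ee$ for $1\le j\le m$, and $y_{m+1}=\infty$. A prime $p$ has \emph{level} $j$ if $y_{j-1}<p\le y_j$. Let $\fc_{i,j}$ be the fractional ideal generated by $x_i(u)$ and the steps $b_l$ with $l\in J_i$, $l\ge j$. It depends only on $u_{<j}$. We factor
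\[(x_i(u))=\fr_i\fa_i,\qquad\text{where }[\fr_i]_p=[\fc_{i,j}]_p\text{ for each $p$ of level $j$},\]
and put $\fa=\fa_1\cdots\fa_k$. The ideal $\fa_i$ is integral. It is supported on primes $p\le Y_i:=\max_{l\in J_i}y_l\le N_i^\ee$, where $Y_i=1$ if $J_i$ is empty.

For $p$ of level $j\le m$, let $s(p)$ be the largest integer with $p^{s(p)}\le y_j^3$. An event is \emph{local at $p$} if it depends only on $u_{<j}$ and on $u_{\ge j}$ modulo $p^{s(p)}$. Its \emph{density} is the maximum, over $u_{<j}$, of the proportion of residues of $u_{\ge j}$ for which it holds.

\begin{lemma}\label{lem:local}
For $1\le s\le s(p)$, the event $[\fa_i]_p\nmid p^{s-1}$ is local at $p$, with density at most $Dp^{-s}$.
\end{lemma}

\begin{proof}
The event says that $x_i\in p^{s-1}\fP\fc_{i,j}$ for some prime $\fP\mid p$ of $K$. Given $u_{<j}$, this depends only on $u_{\ge j}$ modulo $p^s$. If it can occur for $\fP$, then by the definition of $\fc_{i,j}$ some $b_l$ with $l\in J_i$, $l\ge j$ lies outside $\fP\fc_{i,j}$. Given the other coordinates, at most one residue of $u_l$ modulo $p^s$ is then possible.
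\end{proof}

\subsection{The field at each scale}
Let $p\le Y_i$ have level $j$. Inside $K$, define
\[\fb_{i,p}=\sum_{l\in J_i,\ l\ge j}\Z_{(p)}\OO_K\,b_l,\qquad\Lambda_{i,p}=p\fb_{i,p}+\sum_{l\in J_i,\ l\ge j}\Z_{(p)}b_l.\]
The class of $x_i(u)$ in $K/\Lambda_{i,p}$ depends only on $u_{<j}$, and every element of this group has order a power of $p$. Call $p$ \emph{eligible} if $p>2Z_j^2$. The \emph{test primes} of $i$ are the following:
\begin{itemize}
\item for each subfield $F\subseteq K$, the largest eligible $p\le Y_i$ for which $\Lambda_{i,p}$ is not an $\OO_F$-module, denoted by $q_i(F)$;
\item for each $j$, the largest eligible $p\le Y_i$ of level $j$ for which $P_i\not\subseteq\Lambda_{i,p}$, denoted by $q_{i,j}$.
\end{itemize}
If there is no such prime, the corresponding symbol is set equal to $1$.

Let $\T\subset[1,\infty)$ consist of $1$, the numbers $\log N_i$ and $\log L_j$, the numbers $\log\Delta_F$ for $\Q\ne F\subseteq K$, and the logarithms of all test primes. Then $|\T|\ll1$. Call $p$ \emph{ordinary} if
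\[\log p\notin[\ee t,t/\ee]\qquad\text{for all }t\in\T.\]
An ordinary prime of level $j$ satisfies $p>e^{1/\ee}$ and $Z_j\le p^{m\ee}$, so it is eligible.

For an ordinary $p\le Y_i$, consider the subfields $F$ with $\max(\Delta_F,q_i(F))<p$. They include $\Q$, and for each of them the maximum is in fact less than $p^\ee$. This family is closed under composita. Indeed, $\Delta_{FF'}\le(\Delta_F\Delta_{F'})^D$. Also $\Z_{(q)}\OO_{FF'}=\Z_{(q)}\OO_F\OO_{F'}$ whenever $q\nmid\Delta_F$, so $q_i(FF')\le\max(\Delta_F,q_i(F),q_i(F'))$. We denote the largest member of the family by $F_i(p)$. Note that $p$ is unramified in it.

A prime $p$ of level $j$ is \emph{open for $i$} if it is ordinary and $q_{i,j}<p\le Y_i$. The level of an ordinary prime, the fields $F_i(p)$, and the indices for which it is open depend only on the position of $\log p$ relative to $\T$. In particular, they are the same for all ordinary primes in an interval $(\sqrt z,z]$.

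\begin{definition}
An \emph{atom} for $i$ is an ideal $\fg=\fp\OO_K$, where $p$ is open for $i$ and $\fp\mid p$ is a prime of $F_i(p)$. Let $\G_i$ be the set of these atoms. A \emph{configuration} is a set $n$ of pairs $(i,\fg)$ with $\fg\in\G_i$. We write $n_S$, $n_p$, $n_{>z}$ for its parts above the indicated primes. The configuration of $u\in U$ is
\[n(u)=\{(i,\fg):\fg\in\G_i,\ \fg\mid\fa_i\}.\]
\end{definition}

\begin{lemma}\label{lem:independent}
There are numbers $\pi(i,\fp\OO_K)\le1/\Nm\fp$ such that the following holds for every $p$ of level $j\le m$. The set $n_p(u)$ depends only on $u_{<j}$ and on $u_{\ge j}$ modulo $p$. For any fixed $u_{<j}$, if $u_{\ge j}$ is uniform modulo $p$, then the pairs $(i,\fg)$ above $p$ belong to $n_p(u)$ independently, with probabilities $\pi(i,\fg)$.
\end{lemma}

\begin{proof}
Different $i$ involve different coordinates, so fix an $i$ for which $p$ is open. Write $F=F_i(p)$, $\fb=\fb_{i,p}$ and $\Lambda=\Lambda_{i,p}$. Since $p>q_{i,j}$, we have $P_i\subseteq\Lambda$. Hence $x_i$ is uniform in $\Lambda/p\fb$, and $\fp\OO_K\mid\fa_i$ if and only if $x_i\in\fp\fb$. Since $p>q_i(F)$, the group $\Lambda/p\fb$ is an $\OO_F$-submodule of $\fb/p\fb=\bigoplus_{\fp\mid p}\fb/\fp\fb$. It is therefore the direct sum of its projections $V_\fp$. Each $V_\fp$ is a vector space over $\OO_F/\fp$, and is nonzero because $\OO_K\Lambda=\fb$. Take $\pi(i,\fp\OO_K)=1/|V_\fp|$.
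\end{proof}

Our \emph{model} is the random configuration containing each pair $(i,\fg)$ independently with probability $\pi(i,\fg)$. We use $\PP^*$ and $\E^*$ for it.

\section{A weight for the multiplication table}\label{sec:weight}

\subsection{Lengths of atoms}
For $\tau\in\T$, let $\tau'$ be the next element of $\T\cup\{\infty\}$. Cut $(\tau,\tau']$ into \emph{cells} at the points $\sqrt{\tau^2+s\tau}$, $s=1,2,\dots$. For such a cell $I=(t,t']$, put $\xi_I=\tau^2/t^3$. Then
\begin{equation}\label{eq:cells}
t'-t\le\tau/t\le1,\qquad\sum_I\xi_I\ll1,
\end{equation}
and $t'-t\ge\tau/(3t)$ unless $t'\in\T$. For $x>1$, let $\langle x\rangle$ be the right endpoint of the cell containing $x$, and put $\langle\log2\rangle=\log2$. We call $\langle x\rangle-x$ the \emph{rounding error}. The \emph{length} of $\fg\in\G_i$ is $\ell(\fg)=\langle\log\Nm\fg\rangle$. It is at most $\log N_i$, since $\Nm\fg\le Y_i^D\le N_i$ and $\log N_i\in\T$.

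\begin{lemma}\label{lem:mass}
For every $i$ and every cell $I=(t,t']$,
\[\sum_{\fg\in\G_i,\ \ell(\fg)=t'}\pi(i,\fg)\le\log\frac{t'}t+O(\xi_I),\qquad\sum_{\log p\in I}\frac1p=\log\frac{t'}t+O(\xi_I).\]
\end{lemma}

\begin{proof}
The second estimate follows from the prime number theorem. For the first we use the following consequence of a theorem of Thorner and Zaman \cite[Theorem 1.4]{TZ}, applied to the trivial extension; for $F=\Q$ it is classical. If $[F:\Q]\le D$, $\tau\ge\max(1,\log\Delta_F)$, and $(\log x)/\tau$ is large enough in terms of $D$, then
\begin{equation}\label{eq:pit}
\#\{\fp\subset\OO_F:\Nm\fp\le x\}=\Li(x)-\Li(x^\beta)+O\Big(\frac{\tau^2x}{(\log x)^3}\Big).
\end{equation}
Here $\beta$ is the exceptional real zero of $\zeta_F$, and its term is omitted if there is none.

Let $I\subseteq(\tau,\tau']$. The atoms in the sum lie above ordinary primes with $\tau/D<\log p\le\tau'$, and hence with $\tau/\ee<\log p<\ee\tau'$. So they come from a single field $F$, which has $\log\Delta_F\le\tau$. The corresponding primes $\fp$ satisfy $[K:F]\log\Nm\fp\in I$. Sum $1/\Nm\fp$ over this range using \eqref{eq:pit} and partial summation. The three terms contribute $\log(t'/t)$, a nonpositive quantity, and $O(\xi_I)$, respectively.
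\end{proof}

Summing over cells, we get, for $1\le s\le t$,
\begin{equation}\label{eq:mass}
\sum_{s<\ell(\fg)\le t}\pi(i,\fg)\le\log\frac ts+O(1),\qquad\sum_{t\le\ell(\fg)\le t+1}\pi(i,\fg)\ll\frac1t.
\end{equation}
Call a configuration $n$ \emph{tame} if the rounding errors of its elements sum to at most $1/\ee$ and
\[\prod_{p\le y_j,\ n_p\ne\emptyset}p\le L_j^{1/10}\qquad(1\le j\le m).\]
Subsets of tame configurations are tame. In the model, the total rounding error has mean $O(1)$ by \eqref{eq:cells} and Lemma~\ref{lem:mass}, and the logarithm of the product above has mean $O(\ee\log L_j)$. So Markov's inequality gives
\begin{equation}\label{eq:tame}
\PP^*(n\text{ is tame})=1-O(\ee).
\end{equation}

\subsection{The weight}
Consider finite lists $X$ of pairs $(i,t)$, each with a \emph{label} $i\in[k]$ and a \emph{length} $0<t\le\log N_i$. A \emph{relabelling} of $X$ is any such list with the same sequence of lengths. Let $v(X)\in\R^k$ record the total length carried by each label, and define
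\[w(X)=\int_{[0,1]^k}\frac{d\zeta}{\#\{\text{relabellings }X'\text{ of }X:v(X')-v(X)+\zeta\in[0,1]^k\}}.\]
We need two properties. First, $w$ is \emph{decreasing}: adding a pair to $X$ cannot increase it, because every relabelling extends by keeping the label of the new pair. Second, for any family $\mathcal F$ of relabellings of one list,
\begin{equation}\label{eq:volume}
\sum_{X\in\mathcal F}w(X)\le\vol\bigcup_{X\in\mathcal F}\big(v(X)-[0,1]^k\big),
\end{equation}
with equality for the family of all relabellings. This holds because the denominator in $w(X)$ counts the cubes $v(X')-[0,1]^k$ that contain the point $v(X)-\zeta$.

We define $v(n)$ and $w(n)$ for a configuration by means of the list of pairs $(i,\ell(\fg))$. Put $\kappa(t)=\#\{i:\log N_i\ge t\}$. Pairs of length greater than $\log N_{k-1}$ have only one possible label, so they do not affect $w$. We ignore them in the next two proofs.

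\begin{proposition}\label{prop:mean}
We have $\E^*w\gg M(N_1,\dots,N_k)/(N_1\cdots N_k)$.
\end{proposition}

\begin{proof}
Let $a$ run over the squarefree integers composed of primes at most $N_{k-1}$. Let $\mathcal D(a)$ be the set of factorizations $a=d_1\cdots d_k$ in which every prime factor of $d_i$ is at most $N_i$. Put
\[V(a)=\vol\bigcup_{\mathbf d\in\mathcal D(a)}\prod_{i=1}^{k-1}\big[\log(d_i/2),\log d_i\big),\qquad H=\sum_{p\le N_{k-1}}\frac{\kappa(\log p)}p.\]
Koukoulopoulos \cite[Theorems 1.1 and 1.7]{K14} proved, for every $k$, that
\begin{equation}\label{eq:kou}
\frac{M(N_1,\dots,N_k)}{N_1\cdots N_k}\ll e^{-H}\sum_a\frac{V(a)}a.
\end{equation}
(We have rewritten his normalizing factor by Mertens' estimate, and raised his bounds $N_i/2$ on the primes to $N_i$, which can only increase the sum.)

Let $\Pi$ be a random list containing, independently for each $i$ and each $p\le\min(N_i,N_{k-1})$, a Poisson number of copies of $(i,\langle\log p\rangle)$ with mean $1/p$. A Bernoulli variable with mean $\pi\le1/2$ is dominated by a Poisson variable with mean $\pi+O(\pi^2)$. By Lemma~\ref{lem:mass} and \eqref{eq:cells}, the model list can therefore be coupled to lie inside $\Pi\cup\Pi'$, where $\Pi'$ is an independent Poisson list of expected size $O(1)$. As $w$ is decreasing and $\Pi'$ is empty with probability $\gg1$, we get $\E^*w\gg\E w(\Pi)$.

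Each $\mathbf d\in\mathcal D(a)$ describes an outcome of the Poisson variables defining $\Pi$, with probability $e^{-H}/a$. Its relabellings are exactly the members of $\mathcal D(a)$. Let $\rho$ be the total rounding error of this outcome, which depends only on $a$. By the equality case of \eqref{eq:volume}, a maximal $1$-separated subset of $\{v(\mathbf d):\mathbf d\in\mathcal D(a)\}$ in the supremum norm has at most $\sum_{\mathbf d}w(\mathbf d)$ points. Every vector $(\log d_i)_i$ lies within $1+\rho$ of one of them. Thus
\[V(a)\ll(1+\rho)^k\sum_{\mathbf d\in\mathcal D(a)}w(\mathbf d).\]
So the right side of \eqref{eq:kou} is $\ll\E\big[(1+\rho(\Pi))^kw(\Pi)\big]$. Since $\rho$ is increasing, Harris's inequality bounds this by $\E(1+\rho(\Pi))^k\cdot\E w(\Pi)$. Finally,
\[\log\E e^{\rho(\Pi)}\ll\sum_p\frac{\langle\log p\rangle-\log p}p\ll\sum_I\xi_I\ll1.\qedhere\]
\end{proof}

The typical value of $w$ is governed by $\Phi$ instead. As in the moment calculations of \cite{K10}, we solve for the lengths of the longest elements that are moved.

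\begin{proposition}\label{prop:typical}
Put $B=\sqrt{\log\log N_{k-1}}$. With $\PP^*$-probability at least $1-\eta/8$,
\[w(n)\ge\Phi(N_1,\dots,N_k)^{-1}e^{-O_\eta(B)}.\]
\end{proposition}

\begin{proof}
Let $T=\log N_{k-1}$, so that $\log\Phi=\int_1^TQ(\kappa(t))\,dt/t$. We have $w(n)\ge1/R(n)$, where $R(n)$ counts the relabellings that change each coordinate of $v(n)$ by at most $1$. Let $\mathcal H$ be the event that, for all $i$ and $1\le s\le t\le T$, at most $\log(t/s)+C_\eta B$ elements have label $i$ and length in $(s,t]$. By \eqref{eq:mass} and Kolmogorov's maximal inequality, $\PP^*(\mathcal H)\ge1-\eta/16$ for a suitable $C_\eta$. By Markov's inequality it suffices to prove
\begin{equation}\label{eq:first}
\E^*[\one_{\mathcal H}R]\le\Phi e^{O_\eta(B)}.
\end{equation}

Given a relabelling, view each element whose label changes from $i$ to $i'$ as an edge from $i$ to $i'$. Go through these edges in decreasing order of length, keeping those that do not create an undirected cycle. The kept edges form a forest on $[k]$. To a kept edge from $i$ to $i'$ of length $t$, attach the number $h=\min(e^{\lceil\log t\rceil},\log N_i,\log N_{i'})$, so that $h/e<t\le h\le T$. There are $O(B^{2k})$ possibilities for the oriented forest with these numbers. Fix one of them.

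Let $\Gamma(t)$ be the set of edges with $h\ge t$, and let $c_i(t)$ be the size of the component of $i$ in $\Gamma(t)$. An element with label $i$ and length $t$ must receive its new label in that component. Let $n^0$ be $n$ with the kept elements removed; it still lies in $\mathcal H$. Each $c_i$ is a step function with $O(1)$ steps, so the number of ways to relabel a given $n^0$ is at most
\[\exp\Big(\int_1^T\sum_i\log c_i(t)\,\frac{dt}t+O_\eta(B)\Big).\]
The incidence vectors of the edges of a forest are linearly independent. So, once $n^0$ has been relabelled, the condition on $v$ confines the length of each kept edge to an interval of length $O(1)$. By \eqref{eq:mass}, the sum of $\PP^*(n)$ over the choices of the kept elements is
\[\ll\PP^*(n^0)\prod_{\text{edges}}\frac1h=\PP^*(n^0)\exp\Big(-\int_1^T|\Gamma(t)|\,\frac{dt}t\Big).\]
Now $\sum_i\log c_i(t)-|\Gamma(t)|$ is the sum of $Q(c)$ over the component sizes $c$. The nontrivial components lie in $\{i:\log N_i\ge t\}$. Also $Q(1)=0$, and $Q$ is increasing and superadditive on the positive integers. Hence this sum is at most $Q(\kappa(t))$. Summing over $n^0$ and over the forests gives \eqref{eq:first}.
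\end{proof}

\section{Regular elements of progressions}\label{sec:sieve}

We first show that the model describes $n(u)$ with a small relative error, even on rare events.

\begin{lemma}\label{lem:sieve}
Let $S$ be a set of primes and $\alpha$ a tame configuration above $S$. Then
\begin{equation}\label{eq:sieve1}
\PP(n_S=\alpha)=(1+O(\ee))\,\PP^*(n_S=\alpha).
\end{equation}
If $S\subset(y_l,\infty)$, the same holds conditionally on any value of $u_{\le l}$. If $\EE$ is local at a prime outside $S$ and has density $\gamma$, then
\begin{equation}\label{eq:sieve2}
\PP(n_S=\alpha,\ \EE)\ll\gamma\,\PP^*(n_S=\alpha).
\end{equation}
\end{lemma}

\begin{proof}
We prove both estimates together, omitting $\EE$ and taking $\gamma=1$ for the first. After enlarging $\EE$, we may assume that it holds for a proportion exactly $\gamma$ of the residues, whatever the earlier coordinates are.

Let $\chi_j$ be the indicator of all the required conditions at primes of level $j$. By Lemma~\ref{lem:independent} and the Chinese remainder theorem, the proportion $\rho_j$ of residues of $u_{\ge j}$ that satisfy them is independent of $u_{<j}$, and $\prod_j\rho_j=\gamma\,\PP^*(n_S=\alpha)$. Let $S_j$ be the set of $p\in S$ of level $j$ with $\alpha_p=\emptyset$. Define $\psi_j$ like $\chi_j$, but without the conditions at $S_j$. Put $g(p)=\PP^*(n_p\ne\emptyset)\le\min(1/2,kD/p)$, extend $g$ multiplicatively, and put $V_j=\prod_{p\in S_j}(1-g(p))$.

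The fundamental lemma of the sieve \cite[Lemma 6.3]{IK} gives coefficients $\beta_d^\pm\in[-1,1]$, supported on squarefree $d\le L_j^{1/(10m)}$ composed of primes in $S_j$, such that $\sum_d\beta_d^\pm g(d)=(1+O(\ee))V_j$ and
\[\chi_j^-\le\chi_j\le\chi_j^+,\qquad\text{where }\chi_j^\pm=\psi_j\sum_d\beta_d^\pm\,\one[n_p\ne\emptyset\text{ for all }p\mid d].\]
Each term of $\chi_j^\pm$ is $\beta_d^\pm$ times the indicator of an event $E_j$. For fixed $u_{<j}$, this event is a congruence condition on $u_{\ge j}$ that holds for a proportion $\rho_jg(d)/V_j$ of the residues, and its modulus is composed of primes of level $j$. Since $\alpha$ is tame, the moduli of $E_1,\dots,E_j$ have product at most $L_j^{1/5}y_j^3\le L_j^{1/2}$. Conditioning on $u_{<j}$, we obtain
\[\PP(E_1\cap\dots\cap E_j)=\big(1+O(L_j^{-1/2})\big)\frac{\rho_jg(d)}{V_j}\,\PP(E_1\cap\dots\cap E_{j-1}).\]
At level $j$ we have $\sum_dg(d)/V_j\ll(\log L_j)^{O(1)}$. Hence, for any choice of signs,
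\[\E[\chi_1^\pm\cdots\chi_j^\pm]=(1+O(\ee))\rho_j\,\E[\chi_1^\pm\cdots\chi_{j-1}^\pm]+O\big(L_j^{-1/2}(\log L_j)^{O(1)}\rho_1\cdots\rho_j\big).\]
As $L_j\ge L^*$, induction gives $\E\prod_j\chi_j^\pm=(1+O(\ee))\prod_j\rho_j$. Both estimates now follow from the inequalities of the Brun--Hooley sieve \cite{FH},
\[\prod_j\chi_j^+-\sum_j(\chi_j^+-\chi_j^-)\prod_{j'\ne j}\chi_{j'}^+\le\prod_j\chi_j\le\prod_j\chi_j^+.\]
If $S\subset(y_l,\infty)$, only levels above $l$ occur, and the proof of \eqref{eq:sieve1} works with $u_{\le l}$ fixed.
\end{proof}

Next we choose a small set of primes that distinguishes the values of the ideals $\fr_i$. Let $2\le j\le m+1$. For each $i$, and each two values of $\fc_{i,j}$ that differ above some prime of level $j$, put one such prime into a set $\W_j$. Then $|\W_j|\le kZ_j^2\le ky_{j-1}^{2m/\ee}$, and the members of $\W_j$ exceed $y_{j-1}$. Let $\W$ consist of the primes in these sets together with all primes that are not ordinary. By Mertens' estimate,
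\begin{equation}\label{eq:W}
\sum_{p\in\W}\frac1p\ll\log\frac1\ee.
\end{equation}

\begin{definition}
Put $z_\nu=\exp(2^\nu)$. A point $u\in U$ is \emph{regular} if:
\begin{itemize}
\item[(R1)] $n(u)$ is tame;
\item[(R2)] for each ordinary $p$, at most one of the ideals $[\fa_i]_p$ is nontrivial, it divides $p$, and $|n_p(u)|\le1$;
\item[(R3)] $\Omega([\fa]_\W)\le1/\ee$, and $\Omega([\fa]_{\le z_\nu})\le\nu^3/\ee$ for all $\nu\ge1$;
\item[(R4)] $\log\Nm[\fa]_{\le\exp(2\ee t)}\le\sqrt\ee\,t$ for all $t\in\T$;
\item[(R5)] $x_i(u)\notin\Lambda_{i,q}$ whenever $q=q_{i,j}>1$.
\end{itemize}
A function $f$ on configurations is \emph{admissible} if it is nonnegative, decreasing, and zero on configurations that are not tame.
\end{definition}

If $f$ is admissible, then $f(n)\le f(n_S)$ for any set $S$ of primes, and by independence
\begin{equation}\label{eq:drop}
\E^*f(n_S)\le\E^*f/\PP^*(n=n_S).
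\end{equation}
The last probability is $\gg1$ if $S$ omits only one prime. It is $\gg(\log z)^{-O(1)}$ if $S$ consists of the primes above $z\ge3$.

\begin{lemma}\label{lem:regular}
For every admissible $f$ we have $\E[\reg f(n(u))]=(1+O(\sqrt\ee))\,\E^*f$.
\end{lemma}

\begin{proof}
By \eqref{eq:sieve1}, $\E f(n(u))=(1+O(\ee))\E^*f$. We bound the contribution from the failure of each of (R2)--(R5), as a multiple of $\E^*f$. By \eqref{eq:sieve2} and \eqref{eq:drop}, a local event of density $\gamma$ contributes $O(\gamma)$.

By Lemmas~\ref{lem:local} and \ref{lem:independent}, and since different $i$ involve different coordinates, the failure of (R2) at $p$ is a local event of density $O(p^{-2})$. Ordinary primes exceed $e^{1/\ee}$, so these events contribute $O(\ee)$.

Let $\EE_0$ be the event that $[\fa_i]_p\nmid p^{s(p)-1}$ for some $i$ and some $p\le y_m$. At level $j$ we have $p^{s(p)}>y_j^2$, so $\EE_0$ contributes $O(\sum_j1/y_j)=O(\ee)$. Outside $\EE_0$,
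\[\Omega([\fa_i]_p)\le D\sum_{s=1}^{s(p)}\one\big[[\fa_i]_p\nmid p^{s-1}\big].\]
Lemma~\ref{lem:local} therefore gives $\E\big[f(n(u))\one_{\EE_0^c}\,\Omega([\fa]_p)\big]\ll p^{-1}\E^*f$. By Markov's inequality, Mertens' estimates and \eqref{eq:W}, the failure of (R3) contributes $O(\ee\log(1/\ee)+\ee\sum_\nu\nu^{-2})$, and the failure of (R4) contributes $O(\sqrt\ee)$.

Finally let $q=q_{i,j}>1$, so that $P_i\not\subseteq\Lambda_{i,q}$. If all steps of $P_i$ lie in $\Lambda_{i,q}$, then no element of $P_i$ does. Otherwise let $l\in J_i$ be maximal with $b_l\notin\Lambda_{i,q}$. Then $l<j$, and $b_l$ has order at least $q>L_l$ modulo $\Lambda_{i,q}$. So the event $x_i\in\Lambda_{i,q}$ depends only on $u_{\le l}$ and has probability at most $1/L_l$. By the conditional form of \eqref{eq:sieve1} and by \eqref{eq:drop}, it contributes $O(L_l^{-1}(\log L_l)^{O(1)})=O(\ee)$.
\end{proof}

For regular $u,u'$, write $u\sim u'$ if they have the same product $x_1\cdots x_k$, the same ideals $\fr_i$, and the same ideals $[\fa_i]_p$ for all $i$ and all $p$ that are not ordinary.

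\begin{lemma}\label{lem:branch}
Each value $x$ of the product arises from $O_\ee(1)$ equivalence classes.
\end{lemma}

\begin{proof}
It suffices to show that $(\fr_1,\dots,\fr_k)$ takes $O_\ee(1)$ values. Indeed, these ideals and $x$ determine $\fa$, and by (R3) there are at most $k^{1/\ee}$ ways to distribute $[\fa]_\W$ among the $\fa_i$. The ideals $\fc_{i,1}$ are constant. So, by the choice of $\W_j$, it is enough to show for each $j\ge2$ that $([\fc_{i,j}]_{\W_j})_i$ takes $O_\ee(1)$ values.

Fix $j$, and consider the vectors $\mathbf v=u_{<j}$ that come from regular points with product $x$. Write $\fc_i(\mathbf v)=\fc_{i,j}$. Then
\[[(x)]_{\W_j}=\fe(\mathbf v)\prod_i[\fc_i(\mathbf v)]_{\W_j},\]
where $\fe(\mathbf v)=[\fa]_{\W_j}$ is integral and $\Omega(\fe(\mathbf v))\le1/\ee$. For a nonempty set $\Sigma$ of these vectors, let $\fe(\Sigma)$ and $\fc_i(\Sigma)$ be the greatest common divisors of the corresponding ideals over $\Sigma$. Let $\overline\Sigma$ be the affine lattice generated by $\Sigma$.

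Suppose that the ideals $[\fc_i(\mathbf v)]_{\W_j}$ are not all constant on $\Sigma$. Then some prime $\fP$ above a prime $p\in\W_j$ divides the integral ideal $[(x)]_{\W_j}/\big(\fe(\Sigma)\prod_i[\fc_i(\Sigma)]_{\W_j}\big)$. Hence $\Sigma$ is covered by the $k+1$ sets
\[\Sigma_0=\{\mathbf v\in\Sigma:\fe(\mathbf v)\subseteq\fP\fe(\Sigma)\},\qquad\Sigma_i=\{\mathbf v\in\Sigma:\fc_i(\mathbf v)\subseteq\fP\fc_i(\Sigma)\}.\]
Start from the set of all the vectors, and repeat this step on each nonempty set obtained. We show that every branch ends after $O(1/\ee)$ steps, which proves the lemma.

Passing to $\Sigma_0$ increases $\Omega(\fe(\Sigma))$, and no step decreases it. So this happens at most $1/\ee$ times. If $i\ge1$ and $\Sigma_i\ne\emptyset$, then the steps $b_l$ with $l\in J_i$, $l\ge j$ lie in $\fP\fc_i(\Sigma)$. Thus $x_i$ defines an affine map from $\overline\Sigma$ to the $\mathbb F_p$-vector space $\fc_i(\Sigma)/\fP\fc_i(\Sigma)$. It vanishes on $\Sigma_i$ but not on all of $\Sigma$. Consequently $\overline{\Sigma_i}$ either has smaller dimension than $\overline\Sigma$, or has index at least $p>L_{j-1}^\ee$ in it. Each lattice that occurs has covolume between $1$ and $(mL_{j-1})^m$ in its own span, by Hadamard's inequality. So there are $O(1/\ee)$ such steps in each dimension.
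\end{proof}

\section{Proof of Theorem~\ref{thm:essential}}\label{sec:energy}

For regular $u$, write $w(u)=w(n(u))$ and $W(u)=\sum_{u'\sim u}w(u')$. We shall prove the following weighted energy bound.

\begin{proposition}\label{prop:energy}
For every admissible $f$ we have $\E[\reg f(n(u))W(u)]\ll_\ee\E^*f$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:essential} assuming Proposition~\ref{prop:energy}]
The ratio $w/W$ sums to $1$ on each equivalence class. By Lemma~\ref{lem:branch}, every $G\subseteq U$ therefore satisfies
\begin{equation}\label{eq:classes}
\#\{x_1(u)\cdots x_k(u):u\in G\}\gg_\ee\sum_{u\in G\text{ regular}}\frac{w(u)}{W(u)}.
\end{equation}

For (1), take $G=U$ and $f=w\one_{\mathrm{tame}}$. By \eqref{eq:tame} and Harris's inequality, $\E^*f\gg\E^*w$. The Cauchy--Schwarz inequality, Lemma~\ref{lem:regular} and Proposition~\ref{prop:energy} give
\[\E\Big[\reg\frac wW\Big]\ge\frac{\E[\reg w]^2}{\E[\reg wW]}\gg_\ee\E^*w.\]
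Now apply Proposition~\ref{prop:mean}.

For (2), take $f=\one_{\mathrm{tame}}$. By Lemma~\ref{lem:regular} and \eqref{eq:tame}, at most $\eta|U|/8$ points are not regular. By Proposition~\ref{prop:energy}, all but $\eta|U|/8$ regular points have $W\ll_{\ee,\eta}1$. By \eqref{eq:sieve1}, all but $\eta|U|/4$ regular points satisfy the bound of Proposition~\ref{prop:typical}. So if $|G|\ge\eta|U|$, then at least $\eta|U|/2$ terms in \eqref{eq:classes} are at least $\Phi^{-1}e^{-O_{\ee,\eta}(B)}$.
\end{proof}

Consider a pair $u\sim u'$. We mark the objects attached to $u'$ with a dash, and put $\lambda_i=x_i'/x_i$. Then $\fa=\fa'$, and $(\lambda_i)=\fa_i'/\fa_i$ is supported on ordinary primes $p\le Y_i$. All conjugates of $\lambda_i$ have modulus in $[1/2,2]$. There are $O(1)$ algebraic integers of degree at most $D$ whose conjugates all have modulus at most $4$. Hence the ideal $(\lambda_i)$ determines $\lambda_i$ up to $O(1)$ choices.

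Call $p$ \emph{bad for $i$} if $[(\lambda_i)]_p$ is not in the group generated by $\G_i$. Suppose that $p$ is bad for no index, and that some $[(\lambda_i)]_p$ is nontrivial. By (R2), there are $i\ne i'$ with $[\fa_i]_p=[\fa'_{i'}]_p=[\fa]_p$. This ideal is a product of atoms for $i$. The atoms are distinct because the ideal divides $p$, and there is only one because $|n_p|\le1$. The same holds for $i'$. Thus $n_p=\{(i,\fg)\}$ and $n_p'=\{(i',\fg)\}$, where $\fg=[\fa]_p$.

It follows that if no prime above $z$ is bad, then $\alpha'=n'_{>z}$ is obtained from $\alpha=n_{>z}$ by changing labels, and
\begin{equation}\label{eq:ratio}
(\lambda_i)=\fh_i\,\frac{[\fa_i']_{\le z}}{[\fa_i]_{\le z}},\qquad\text{where }\fh_i=\prod_{(i,\fg)\in\alpha'}\fg\prod_{(i,\fg)\in\alpha}\fg^{-1}.
\end{equation}
We say that the pair has \emph{order} $0$ if it has no bad prime, and order $\nu\ge1$ if its largest bad prime lies in $(z_{\nu-1},z_\nu]$.

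\begin{lemma}\label{lem:key}
Let $\nu\ge1$ and $z=z_\nu$. Let $\EE(\alpha,\alpha')$ be the set of $u$ for which there is a pair $u\sim u'$ of order $\nu$ with $n_{>z}=\alpha$ and $n'_{>z}=\alpha'$. Then $\EE(\alpha,\alpha')$ is covered by local events whose densities sum to $O(z^{-1/4})$, none of them at an ordinary prime greater than $z$.
\end{lemma}

\begin{proof}
Fix $i$, and consider only those pairs in the statement for which some prime in $(\sqrt z,z]$ is bad for $i$. We may assume that there is such a pair. Let $p_0\le Y_i$ be an ordinary prime in this interval, and let $j$ be its level. We refer to the values of $\lambda_i$ for these pairs as \emph{ratios}.

If $t\in\T$ and $e^t\ge p_0$, then $z<p_0^2<e^{2\ee t}$. So by \eqref{eq:ratio} and (R4), every ratio satisfies
\begin{equation}\label{eq:small}
(\lambda)=\fh_i\,\fs'/\fs\quad\text{for integral ideals with}\quad\Nm\fs,\ \Nm\fs'\le e^{\sqrt\ee\,t}.
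\end{equation}
The ideal $\fh_i$ is the same for all ratios. Call a ratio $\lambda$ \emph{stable} if $\lambda\Lambda_{i,q}=\Lambda_{i,q}$ for every test prime $q\ge p_0$ of $i$.

\smallskip
\noindent\textbf{Step 1: Unstable ratios.}
Suppose that stability fails at a test prime $q$ of level $j'$, and write $\Lambda=\Lambda_{i,q}$. Since $q$ is not ordinary, $\lambda$ is a unit above $q$, so it acts bijectively on $\fb_{i,q}/q\fb_{i,q}$. Hence $\lambda b_l\notin\Lambda$ for some $l\in J_i$ with $l\ge j'$. A point $u$ with this ratio satisfies
\[\lambda x_i(u)\in P_i+\Lambda.\]
This event is local at $q$. The right side is a union of at most $Z_{j'}\le\sqrt q$ cosets of $\Lambda$, so by varying $u_l$ we see that the density is at most $q^{-1/2}$. There are at most $X^D$ integral ideals of norm at most $X$, so \eqref{eq:small} with $t=\log q$ leaves $O(q^{2D\sqrt\ee})$ possible ratios. As $q>z$, the total density from this step is $O(z^{-1/4})$.

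\smallskip
\noindent\textbf{Step 2: Quotients of stable ratios.}
Let $\mu=\lambda/\lambda^*$ be a quotient of two stable ratios, and let $t\in\T$ satisfy $e^t\ge p_0$. The ideal $\fh_i$ cancels in $(\mu)$. By \eqref{eq:small}, there is a positive integer $g\le e^{2\sqrt\ee\,t}$ such that $g\mu$ is an algebraic integer. Its conjugates have modulus at most $4g$. Since $t>1/\ee$,
\begin{equation}\label{eq:disc}
|\operatorname{disc}\Z[g\mu]|\le(8g)^{D^2}<e^t,\qquad|\mathrm N_{K/\Q}(g\mu-g)|\le(5g)^D<e^t.
\end{equation}
Moreover, $\Lambda_{i,q}$ is a $\Z[g\mu]$-module for every test prime $q\ge p_0$ of $i$.

\smallskip
\noindent\textbf{Step 3: Stable ratios when $p_0$ is open for $i$.}
We claim that $F=\Q(\mu)$ is contained in $F_i(p_0)$. Otherwise $e^t:=\max(\Delta_F,q_i(F))\ge p_0$, and $t\in\T$. By \eqref{eq:disc},
\[\big[\OO_F:\Z[g\mu]\big]^2\Delta_F<e^t.\]
So $e^t$ is the test prime $q=q_i(F)$, and $q$ does not divide the index. Then $\OO_F\subseteq\Z_{(q)}[g\mu]$, so $\Lambda_{i,q}$ is an $\OO_F$-module. This contradicts the definition of $q_i(F)$ and proves the claim.

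Thus $[(\mu)]_p$ lies in the group generated by $\G_i$ for every ordinary $p\in(\sqrt z,z]$. It follows that the primes in this interval that are bad for $i$ are the same for all stable ratios. Choose one such prime $p$. Every $u$ with a stable ratio has $[\fa]_p\ne(1)$, since $\fa_i$ and $\fa_i'$ both divide $\fa$. By Lemma~\ref{lem:local}, this is a local event of density $O(z^{-1/2})$.

\smallskip
\noindent\textbf{Step 4: Stable ratios when $p_0$ is not open for $i$.}
Now $q=q_{i,j}\ge p_0$. Write $\Lambda=\Lambda_{i,q}$ and take $t=\log q$. We claim that a stable ratio is determined by $(u_{<j},u'_{<j})$. Suppose that two pairs with the same such data have stable ratios $\lambda$ and $\lambda^*$. Let $x$ and $x^*$ be their values of $x_i(u)$. Then $x\equiv x^*$ and $\lambda x\equiv\lambda^*x^*$ modulo $\Lambda$. By stability, $(\mu-1)x\in\Lambda$.

The integer $c=\mathrm N_{K/\Q}(g\mu-g)$ is a multiple of $g\mu-g$ in $\Z[g\mu]$, so $cx\in\Lambda$. By (R5), $x\notin\Lambda$, and hence $q\mid c$. But $|c|<q$ by \eqref{eq:disc}. So $c=0$ and $\mu=1$, as claimed.

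There are therefore at most $Z_j^2\le z^{2m\ee}$ stable ratios. For each, choose a prime $p\in(\sqrt z,z]$ that is bad for $i$, and use the event $[\fa]_p\ne(1)$ as in Step 3. The total density is $O(z^{2m\ee-1/2})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
Write $W=\sum_{\nu\ge0}W_\nu$ according to the order of the pair.

In a pair of order $0$, the configuration $n'$ is a relabelling of $n$. Given $u$, it determines $u'$ up to $O(1)$ choices, by \eqref{eq:ratio} with $z=1$. Taking norms there and using (R1), we get $v(n')=v(n)+O(1/\ee)$. So \eqref{eq:volume} gives $W_0\ll_\ee1$, and this term is acceptable by Lemma~\ref{lem:regular}.

Now let $\nu\ge1$, $z=z_\nu$ and $\alpha=n_{>z}(u)$. The ideals $[\fa_i']_{\le z}$ form a factorization of $[\fa]_{\le z}$. By \eqref{eq:ratio} and (R3), $u$ and $\alpha'$ therefore determine $u'$ up to $O(k^{\nu^3/\ee})$ choices. Since $w(u')\le w(\alpha')$,
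\[W_\nu(u)\ll k^{\nu^3/\ee}\sum_{\alpha'}w(\alpha')\,\one_{\EE(\alpha,\alpha')}(u).\]
If $\EE(\alpha,\alpha')$ is nonempty, then $\alpha'$ is a relabelling of $\alpha$. By \eqref{eq:ratio}, (R1) and (R3), it satisfies $v(\alpha')=v(\alpha)+O(2^\nu\nu^3/\ee)$. So, for each $\alpha$, the sum of $w(\alpha')$ over all such $\alpha'$ is $O((2^\nu\nu^3/\ee)^k)$ by \eqref{eq:volume}. Lemma~\ref{lem:key} and \eqref{eq:sieve2}, with $S$ the set of ordinary primes above $z$, give
\[\PP(\EE(\alpha,\alpha'))\ll z^{-1/4}\,\PP^*(n_{>z}=\alpha).\]
We use $f(n(u))\le f(\alpha)$, sum over $\alpha$, and apply \eqref{eq:drop}. This yields
\[\E[\reg f(n(u))W_\nu(u)]\ll k^{\nu^3/\ee}\Big(\frac{2^\nu\nu^3}\ee\Big)^kz^{-1/4}\,\E^*f(n_{>z})\le\exp\big(O_\ee(\nu^3)-2^{\nu-2}\big)\,\E^*f.\]
The sum over $\nu$ converges, which completes the proof.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

The function $\Phi$ in Theorem~\ref{thm:doubling} is the correct one for all sizes. Put $h_j=\log(\log N_j/\log N_{j-1})$. Let $A_i$ be the set of squarefree $n\le N_i$ that have at least $h_j-C\sqrt{1+h_j}$ prime factors in $(N_{j-1},N_j]$ for every $j\le\min(i,k-1)$. For a large constant $C$, the Tur\'an--Kubilius inequality gives $|A_i|\asymp N_i$, so $|A_i+A_i|\ll|A_i|$. Let $g$ be the multiplicative function with $g(p^s)=(k-j+1)^s$ for $N_{j-1}<p\le N_j$, $j<k$, $s\le k$, and with $g(p^s)=1$ otherwise. Every $n\in A_1\cdots A_k$ satisfies
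\[\log g(n)\ge\sum_{j<k}(k-j+1)h_j\log(k-j+1)-O_k\big(\sqrt{\log\log N_{k-1}}\big).\]
By Shiu's theorem \cite{Shiu}, the mean of $g$ up to $N_1\cdots N_k$ is $\ll_k\exp\big(\sum_{j<k}(k-j)h_j\big)$. Hence
\[|A_1\cdots A_k|\le\frac{N_1\cdots N_k}{\Phi(N_1,\dots,N_k)}\exp\Big(O_k\big(\sqrt{\log\log N_{k-1}}\big)\Big).\]

The constant in Theorem~\ref{thm:main} must depend on the rank. Let $r$ be a power of $2$, let $\zeta$ be a primitive $2r$-th root of unity, and let
\[P=\Big\{\sum_{l=0}^{r-1}u_l\zeta^l:u_l\in\{-1,0,1\}\Big\}.\]
Then $|P|=3^r$ and $\zeta P=P$. Every nonzero element of $P\cdot P$ thus has at least $2r$ representations, so $|P\cdot P|\ll|P|^2/\log|P|=o(M(|P|,|P|))$ as $r\to\infty$. This example relies on roots of unity. We do not know whether the constant can be taken independent of the rank for progressions of integers.

\end{document}
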